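# Singular HJB equations with controlled diffusion and their Gaussian fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper treats Hamilton–Jacobi–Bellman equations on $\mathbb R^d$ that are driven by space-time white noise and in which the control acts on the diffusion coefficient. Such equations are fully nonlinear, and they lie outside the theories of regularity structures and paracontrolled distributions. We show that the renormalised solutions converge in law for every $d\ge1$ and every uniformly elliptic Bellman operator, with no smoothness or smallness assumption. The limit is a linear equation with a homogenized diffusion matrix. Unless the operator is linear, it contains a new white noise, independent of the driving one. We deduce this from a central limit theorem in the stochastic homogenization of convex fully nonlinear parabolic equations, which holds around a general macroscopic profile.

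## 1. Introduction

We study the singular Hamilton–Jacobi–Bellman (HJB) equation
$$\partial_th=F(\nabla^2h)+\xi,\qquad h(0)=h_0,\qquad F(M)=\sup_{a\in\mathcal A}a:M,\tag{1.1}$$
on $\mathbb R^d$. Here $\xi$ is space-time white noise, $\mathcal A$ is a nonempty compact set of positive definite matrices, and $a:M=\operatorname{tr}(aM)$. Pucci's maximal operator is an example.

Formally, $h$ is the value function
$$h(t,x)=\sup_{a}\mathbf E\Big[\int_0^t\xi(t-s,X_s)\,ds+h_0(X_t)\Big],\qquad dX_s=\sqrt{2a_s}\,dB_s,\quad X_0=x,$$
of a controller who chooses the diffusion matrix $a_s\in\mathcal A$ and collects a white noise reward.

The theory of singular HJB equations has so far dealt with control of the drift. Zhang, Zhu and Zhu [ZZZ22] proved global well-posedness for $\partial_tu=\Delta u+H(\nabla u)+b\cdot\nabla u+f$ with distributions $b,f$, and applied it to the KPZ equation on the line. Becherer, Perkowski, Sun and Villanueva Mariz [BPSV26] developed viscosity solutions and control representations for equations of this type. Sauer and Steele [SS26] obtained global solutions of the periodic generalised KPZ equation in the full subcritical regime.

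These works rest on local theories [Hai14, GIP15] in which the nonlinearity becomes negligible at small scales. The quasilinear theories [OW19, GH19] are still linear in the Hessian, and the fully nonlinear theory of Lions and Souganidis [LS98] concerns roughness in time only. In (1.1) the nonlinearity has the same strength at all scales, and a non-smooth function is applied to a distribution of regularity below $-1-d/2$.

After mollification of the noise, (1.1) becomes a question about fluctuations in stochastic homogenization. For fully nonlinear equations, qualitative homogenization is due to Caffarelli, Souganidis and Wang [CSW05]. Rates were obtained in [CS10, AS14, LS15], the best being algebraic with a small exponent. Optimal estimates are known for linear non-divergence equations [AL17]. In divergence form, optimal estimates and Gaussian limits are available; see [NS97, GOS01, DGO20, FN21]. The divergence-form arguments use energy estimates, which have no analogue here. To our knowledge, neither the size nor the law of the fluctuations had been determined for a genuinely nonlinear Bellman operator.

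### 1.1. Main results

Fix $\rho\in C_c^\infty((-1,1)\times B_1)$ with $\rho\ge0$ and $\int\rho=1$. Set $\xi_\varepsilon=\rho_\varepsilon*\xi$, where $\rho_\varepsilon(t,x)=\varepsilon^{-d-2}\rho(t/\varepsilon^2,x/\varepsilon)$. Let $\xi'$ be a white noise independent of $\xi$. We write $(\xi,v_\varepsilon)\Rightarrow(\xi,v)$ for joint convergence in law of any finite family of variables $\xi(\psi_j)$ and $\langle v_\varepsilon(t_i),\phi_i\rangle$, with $t_i>0$ and continuous, compactly supported test functions.

**Theorem 1.1.** *Let $d\ge1$ and let $F$ be as in (1.1). There are a positive definite matrix $\bar A$, a number $\sigma\ge1$ and deterministic functions $c_\varepsilon(t)$, depending only on $\mathcal A$ and $\rho$, with the following property. Let $h_0$ be bounded and uniformly continuous, and let*
$$\partial_th_\varepsilon=F(\nabla^2h_\varepsilon)+\xi_\varepsilon,\qquad h_\varepsilon(0)=h_0 .$$
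*Then $(\xi,h_\varepsilon-c_\varepsilon)\Rightarrow(\xi,h)$, where*
$$\partial_th=\bar A:\nabla^2h+\xi+\sqrt{\sigma^2-1}\,\xi',\qquad h(0)=h_0.$$
*Moreover $\varepsilon^{1+d/2}c_\varepsilon(t)\to\bar c\,t$ for a constant $\bar c$. If $\mathcal A$ has more than one element, then $\bar c>0$ and $\sigma>1$.*

When $\sigma>1$, the limit is not a function of $\xi$. Thus (1.1) has a renormalised solution in law, but the approximations do not converge in probability. Creation of new noise is known for semilinear equations in the presence of variance blowup [Hai24]. Here it occurs for every nonlinear $F$.

Theorem 1.1 follows from a result for general convex operators. Assume:

**(H)** $F$ is convex, and for some $\Lambda\ge1$ one has $\Lambda^{-1}\operatorname{tr}N\le F(M+N)-F(M)\le\Lambda\operatorname{tr}N$ for all symmetric $M$ and all $N\ge0$.

Let $g\in C^3(\mathbb R^d)$ have bounded second and third derivatives, and consider
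$$\partial_tu_\varepsilon=F(\nabla^2u_\varepsilon)+\varepsilon^{1+d/2}\xi_\varepsilon,\qquad u_\varepsilon(0)=g.\tag{1.2}$$
The forcing is a stationary field of size one that oscillates at scale $\varepsilon$.

**Theorem 1.2.** *Assume (H). There are an operator $\bar F$ satisfying (H) and a locally bounded Borel function $\sigma\ge1$ on symmetric matrices, depending only on $F$ and $\rho$, such that the following holds.*

*(i) $\bar F$ is of class $C^1$. The functions $u_\varepsilon$ converge in probability, locally uniformly, to the solution of $\partial_t\bar u=\bar F(\nabla^2\bar u)$, $\bar u(0)=g$.*

*(ii) $\big(\xi,\varepsilon^{-1-d/2}(u_\varepsilon-\mathbb Eu_\varepsilon)\big)\Rightarrow(\xi,v)$, and the covariances converge, where*
$$\partial_tv=D\bar F(\nabla^2\bar u):\nabla^2v+\xi+\sqrt{\sigma^2(\nabla^2\bar u)-1}\,\xi',\qquad v(0)=0 .\tag{1.3}$$

Equation (1.3) is understood by duality. Run the diffusion with generator $D\bar F(\nabla^2\bar u):\nabla^2$ backward from time $t_1$ with initial density $\phi$, and let $\bar\phi(t,\cdot)$ be its density at time $t$. Then $\langle v(t_1),\phi\rangle$ is the Wiener integral of $\bar\phi\,1_{0<t<t_1}$ against the noise in (1.3).

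**Remark 1.3.** The differentiability of $\bar F$ is part of the conclusion; $F$ itself may have corners. We do not treat first-order terms or non-convex operators, so these theorems complement [ZZZ22] and do not contain it. We centre by expectations, and we do not determine the sharp order of the bias $\mathbb Eu_\varepsilon-\bar u$.

### 1.2. Sketch of proof and structure of the paper

The Malliavin derivative of the solution is a smoothing of the occupation density $p$ of the optimally controlled diffusion. By the Clark–Ocone formula, it suffices to find a two-scale expansion of this derivative in $L^2$. There are two obstacles. The optimal coefficient is only measurable, and we have no useful mixing estimate for it. Also, Krylov's estimate bounds $p$ only in $L^{1+1/d}$.

Section 2 collects classical estimates and shows that the solution is a convex function of the noise. In Section 3 we construct correctors and prove that solutions are close to quadratic polynomials above a random scale with all moments. This follows Evans' perturbed test function method [Eva92] and the large-scale regularity scheme of [AL89, AS14].

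Section 4 contains the main new step. Convexity forces the average diffusion matrix of the optimal process to lie near the subdifferential of $\bar F$. We show that this subdifferential is a single point. A corner would produce two nearly optimal processes with different diffusivities. They would have to visit the same places, and there the Gaussian noise makes the optimum unique. Rounding of corners by disorder is an idea of Aizenman and Wehr [AW90]. Here ellipticity makes it work in every dimension.

In Section 5, a Calderón–Zygmund perturbation at a random Lipschitz scale, similar in spirit to [DO20], gives higher integrability of local averages of $p$. No rate for the linearised problem is needed. Section 6 proves Theorem 1.2, and Section 7 applies it to (1.1).

### 1.3. Conventions and notations

Constants $C,c$ may change from line to line. Points are written $z=(t,x)$, $z'=(t',x')$, and so on. The letter $\pi$ denotes an affine function of $x$ alone.

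| Notation | Meaning |
|---|---|
| $\lvert z\rvert=\lvert t\rvert^{1/2}\vee\lvert x\rvert$, $\ Rz=(R^2t,Rx)$ | parabolic distance and scaling |
| $\mathcal B_r(z)$ | closed parabolic ball |
| $Q_r(z)=[t-r^2,t]\times\bar B_r(x)$ | past cylinder |
| $\mathcal A_\Lambda$ | symmetric matrices with spectrum in $[\Lambda^{-1},\Lambda]$ |
| $\mathbb E$, $\ \mathbf E_z$ | expectation over the noise, over a diffusion |
| $\tau_z$, $\ \mathcal F_t$, $\ D$ | shift, filtration and Malliavin derivative of the noise |
| $\check\rho(z)=\rho(-z)$ | reflected mollifier |

## 2. Preliminaries

Put $R=1/\varepsilon$ and $U(z)=R^2u_\varepsilon(z/R)$. From now on $\xi$ denotes the rescaled white noise $R^{-1-d/2}\xi(\cdot/R)$. Then
$$\partial_tU=F(\nabla^2U)+\eta,\qquad\eta=\rho*\xi .\tag{2.1}$$
The field $\eta$ is smooth and grows sublinearly. For continuous data of polynomial growth, (2.1) has a unique solution of polynomial growth. It is classical after the initial time and obeys the comparison principle [Kry80, Wan92]. The difference of two solutions solves a linear equation with a Borel coefficient in $\mathcal A_\Lambda$.

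### 2.1. Estimates for non-divergence equations

For Borel $a:\mathbb R^{1+d}\to\mathcal A_\Lambda$, an *$a$-diffusion* is a strong Markov process $Z_s=(t-s,X_s)$ with $dX_s=\sqrt{2a(Z_s)}\,dB_s$, obtained as a limit of diffusions with mollified coefficients. One always exists [Kry73, Bas98], and any choice will do. For classical $w$ and bounded stopping times $\zeta$, Itô's formula reads
$$w(z)=\mathbf E_z\Big[w(Z_\zeta)+\int_0^\zeta(\partial_tw-a:\nabla^2w)(Z_s)\,ds\Big].$$

**Lemma 2.1.** *The following hold with constants $C,c$ and $\alpha,\gamma\in(0,1)$ that depend only on $d$ and $\Lambda$.*

*(i) $\mathbf P_z(\sup_{s\le r^2}|X_s-x|\ge\lambda r)\le Ce^{-c\lambda^2}$. The exit time $\zeta$ from $Q_r(z)$ satisfies $\mathbf E_z\zeta\ge cr^2$.*

*(ii) $\mathbf E_z\int_0^{r^2}|f(Z_s)|\,ds\le Cr^{d/(d+1)}\big\|e^{-|x'-x|/r}f(z')\big\|_{L^{d+1}([t-r^2,t]\times\mathbb R^d)}$.*

*(iii) If $\Gamma\subset Q_r(t-r^2,x)$ and $|\Gamma|\ge|Q_r|/3$, then $\mathbf E_z\int_0^{2r^2}1_\Gamma(Z_s)\,ds\ge cr^2$.*

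*(iv) Let $w$ solve $\partial_tw=a:\nabla^2w$ in the cylinder under consideration, or let $w=\mathbf E_\cdot\int_0^\infty k(Z_s)ds$ with $0\le k\in C_c$ vanishing there. Then $[w]_{\alpha;Q_{r/2}}\le Cr^{-\alpha}\sup_{Q_r}|w|$. If $w\ge0$ and the cylinder is $[t-r^2/4,t+r^2]\times B_r(x)$, then $\sup_{\mathcal B_{r/4}(z)}w\le Cw(t+r^2,x)$.*

*(v) Let $\partial_tw=a:\nabla^2w$ and $|w|\le1$ in $[0,9]\times B_3$, and let $\lambda\ge1$. For all $z_1\in[1,3]\times B_1$ outside a set of measure $C\lambda^{-\gamma}$, there is $\pi$ with $|w-\pi|\le\lambda|\cdot-z_1|^2$ on $Q_{1/2}(z_1)$.*

*(vi) If $G$ satisfies (H), $G(0)=0$, and $\partial_tv=G(\nabla^2v)$ in $Q_1$ in the viscosity sense, then $\|v\|_{C^{2+\alpha}(Q_{1/2})}\le C\sup_{Q_1}|v|$.*

Item (i) is elementary. Item (ii) is Krylov's estimate [Kry80], localised by (i) and the strong Markov property. Item (iii) is from [Kry12], and (iv) is the Krylov–Safonov theorem [KS80]. Item (v) is the $W^{2,\gamma}$ estimate [Wan92, Dan15], and (vi) is the Evans–Krylov theorem; see [Wan92].

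For a random field $f$, item (ii) gives
$$\mathbb E\,\sup\,\mathbf E_z\int_0^{r^2}|f(Z_s)|\,ds\le Cr^2\sup_{z'}\|f(z')\|_{L^{d+1}(\Omega)},\tag{2.2}$$
where the first supremum is over all diffusions. Here and below, quantities that depend on the choice of diffusion are always estimated by measurable ones.

### 2.2. Convexity in the noise

Let $U$ solve (2.1) from time $s$ with deterministic data. Choose a Borel selection $a\in\partial F(\nabla^2U)\subset\mathcal A_\Lambda$. We call an $a$-diffusion *optimal*. Let $p_z$ be its space-time occupation density from $z$ down to time $s$. If $U'$ solves (2.1) with forcing $\eta'$, convexity gives
$$(\partial_t-a:\nabla^2)(U'-U)\ge\eta'-\eta.\tag{2.3}$$
For $k\in L^2(\mathbb R^{1+d})$, let $U^k$ be the solution driven by $\xi+k$.

**Lemma 2.2.** *(i) The map $k\mapsto U^k(z)$ is convex and $C(t-s)^{1/4}$-Lipschitz. Almost surely $DU(z)=\check\rho*p_z$, and*
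$$\mathbb P\big(|U(z)-\mathbb EU(z)|>\lambda(t-s)^{1/4}\big)\le2e^{-c\lambda^2}.$$

*(ii) If $k$ is bounded with compact support, then $\mathbb E[U^{yk}+U^{-yk}-2U](z)\le C_ky^2$ for $y\in\mathbb R$. The constant is independent of $z$, $s$ and the data, and is unchanged by translations of $k$.*

*Proof.* By (2.3), $U^k(z)-U(z)\ge\int k\,\check\rho*p_z$. This holds at every shift of the noise, so the map is convex with subgradient $\check\rho*p_z$. Since $\check\rho*p_z\le C$, Lemma 2.1(ii) gives
$$\int(\check\rho*p_z)^2\le C\int p_z^{1+1/d}\le C(t-s)^{1/2}.$$
Concentration and Malliavin differentiability are standard for such Lipschitz functionals [Bog98]. The derivative equals the subgradient because a convex function is differentiable almost everywhere along each line.

For (ii), condition on the part of $\xi$ orthogonal to $k$. Then $U^{yk}(z)=f(Y+y)$, where $Y$ is Gaussian with variance $\|k\|_2^{-2}$ and $f$ is convex. The Lipschitz constant of $f$ is at most $\int\sup_x|\rho*k|\,dt$. The mean second difference is at most $y^2$ times the total mass of $f''$ times the maximum of the density of $Y$. ∎

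## 3. Correctors and large-scale regularity

### 3.1. The effective operator

Let $V^M_s$ solve $\partial_tV=F(M+\nabla^2V)+\eta$ with $V(s)=0$. Then $\frac12x\cdot Mx+V_s^M$ solves (2.1).

**Proposition 3.1.** *There are an operator $\bar F$ satisfying (H) and a stationary field $\mathcal X\ge1$, with $\sup_{\mathcal B_1}\mathcal X\in L^q(\Omega)$ for all $q<\infty$, such that*
$$|V^M_s(t',x')-(t'-s)\bar F(M)|\le r\tag{3.1}$$
*whenever $r\ge\mathcal X(z)$, $|M|\le r$, $s\le t'$ and $(s,x'),(t',x')\in\mathcal B_r(z)$.*

*Proof.* Write $\sup_r$ for the supremum over the parameters in (3.1) with $z=0$. The variable
$$\mathcal N=1+\sup_z\frac{(|\eta|+|\partial_t\eta|+|\nabla\eta|)(z)}{1+|z|}$$
has all moments. By comparison, $V_s^M(t',x')-(t'-s)F(M)$ is $C\mathcal Nr^3$-Lipschitz in all parameters in this range. For the dependence on $t'$ and $x'$, translate the forcing. A net of mesh $r^{-3}$ and Lemma 2.2(i) give
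$$\big\|\sup\nolimits_r|V-\mathbb EV|\big\|_{L^q(\Omega)}\le C_qr^{3/5},\qquad r\ge1 .\tag{3.2}$$

Let $m(t)=\mathbb EV_0^M(t,0)$, and apply (3.2) to the operator $F(M+\cdot)-F(M)$. Summing over dyadic $r$ gives, for $t\ge1$,
$$|V_0^M(t,x)-m(t)|\le Y(\sqrt t+|x|)^{2/3}\quad\text{for all }x,\qquad\mathbb EY\le C,$$
uniformly in $M$ and $t$. For $0\le s\le t$, we have $(V_0^M-V_t^M)(t+s,0)=\mathbf E\,V_0^M(t,X_s)$ for some diffusion. Hence
$$|m(t+s)-m(t)-m(s)|\le Ct^{1/3}.$$
By approximate subadditivity [Ham62], the limit $\bar F(M)=\lim m(t)/t$ exists. A dyadic summation gives
$$|m(t)-t\bar F(M)|\le C(1+t)^{1/3}.\tag{3.3}$$

The map $M\mapsto V_0^M$ is convex, since an average of solutions is a supersolution. Together with comparison, this gives (H) for $\bar F$. By (3.2) and (3.3),
$$\mathcal Y=\sup_{r\ge1}r^{-2/3}\sup\nolimits_r|V^M_s-(t'-s)\bar F(M)|$$
has all moments. Also $\mathcal Y\circ\tau_z\le C\mathcal Y$ for $|z|\le1$. Take $\mathcal X(z)=(1\vee\mathcal Y^3)\circ\tau_z$. ∎

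Let $\mathcal P$ be the set of polynomials $P=\frac12x\cdot Mx+t\bar F(M)+\pi(x)$. By (3.1), if $r\ge\mathcal X(z)\vee|\nabla^2P|$, there is a solution $\hat P$ of (2.1) on $Q_r(z)$ with
$$|\hat P-P|\le r.\tag{3.4}$$

**Lemma 3.2.** *There are $\theta\in(0,1/2)$, $r_0$ and $C$ with the following property. Let $r\ge r_0\vee\mathcal X(z)$ and $r^{-1/2}\le\delta\le1$. Suppose that $U$ solves (2.1) and $|U-P|\le\delta r^2$ on $Q_r(z)$, where $P\in\mathcal P$ and $|\nabla^2P|\le r/2$. Then there is $P'\in\mathcal P$ with*
$$|\nabla^2P'-\nabla^2P|\le C\delta,\qquad|U-P'|\le\delta(\theta r)^2\ \text{ on }Q_{\theta r}(z).$$

*Proof.* Choose $\theta$ so that the constant in Lemma 2.1(vi) makes the second-order Taylor remainder at most $\theta^2/2$ on $Q_\theta$. Suppose that the claim fails along a sequence with $r\to\infty$. Set $M=\nabla^2P$ and
$$v_r=\frac{(U-P)(z+r\,\cdot)}{\delta r^2},\qquad G_r(N)=\frac{\bar F(M+\delta N)-\bar F(M)}{\delta}.$$
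Replacing $P$ by $\hat P$ changes $v_r$ by at most $r^{-1/2}$. So Lemma 2.1(iv) gives a subsequence along which $v_r\to v$ and $G_r\to G$ locally uniformly, with $G$ satisfying (H) and $G(0)=0$.

By (3.4), each polynomial $\frac12x\cdot Nx+tG(N)+\pi$ is a limit of exact solutions of (2.1), rescaled in the same way. Hence $v$ satisfies comparison with these polynomials on all subcylinders. It is therefore a viscosity solution of $\partial_tv=G(\nabla^2v)$.

Take the Taylor polynomial of $v$ at the origin, replace $G$ by $G_r$ in its time coefficient, scale back, and add $P$. For large $r$ this is an admissible $P'$, a contradiction. ∎

### 3.2. Approximation by quadratic polynomials

Fix $T>0$ and $g$. Until Section 7, $U$ solves (2.1) with $U(0,x)=R^2g(x/R)$. In Sections 3 and 4, constants may depend on $T$, and they depend on $g$ only through bounds for $\nabla^2g$ and $\nabla^3g$.

Let $P\in\mathcal P$ agree at $t=0$ with the second-order Taylor polynomial of $g$ at $x_0$. By comparison, $|\bar u-P|\le C(|x-x_0|+\sqrt t)^3$. Lemma 2.1(vi), applied to $\bar u-P$ in cylinders of radius comparable to $\sqrt t$, shows that $\nabla^2\bar u$ is bounded and $\alpha$-Hölder on $[0,T]\times\mathbb R^d$.

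Put $\bar U(z)=R^2\bar u(z/R)$ and $M(z)=\nabla^2\bar u(z/R)$. The Taylor polynomial $P_z\in\mathcal P$ of $\bar U$ at $z$ satisfies
$$|\bar U-P_z|\le CR^{-\alpha}|\cdot-z|^{2+\alpha}.$$
Define
$$\Omega_R=\{\mathcal X(z)\le(R+|z|)^{1/40}\text{ for all }z\},\qquad\mathcal D_R=[0,TR^2]\times B_{R^2}.$$
Then $\mathbb P(\Omega_R^c)\le C_qR^{-q}$ for every $q$.

**Proposition 3.3.** *Let $\beta=\alpha^2/8$. There are $C$ and $r_1$ such that, for large $R$, the following hold on $\Omega_R$.*

*(i) $|U-\bar U|\le CR^{2-\alpha/2}$ on $[0,TR^2]\times B_{2R^2}$.*

*(ii) For $z\in\mathcal D_R$ and $r_1\vee\mathcal X(z)\le r\le R^{1/2}$, there is $\pi$ with*
$$|U-P_z-\pi|\le Cr^{2-\beta}\quad\text{on }Q_r(z)\cap\{t'\ge0\}.$$

*Proof.* By comparison, $U$ and the solution $P_{(0,x)}(0,\cdot)+V_0^{M(0,x)}$ differ at $z'$ by at most $C(|x'-x|+\sqrt{t'})^3/R$. With (3.1), this has two consequences. First, $|U-\bar U|\le C(R^2+|x|)$ on $\Omega_R$. Second, if $r_1\vee\mathcal X(z)\vee\sqrt t\le r\le R$, then
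$$|U-P_z|\le Cr+Cr^{2+\alpha}R^{-\alpha}\quad\text{on }Q_r(z)\cap\{t'\ge0\}.\tag{3.5}$$

(i) Let $r=R^{1/2}$ and $\delta=C_1R^{-\alpha/2}$. The function $U-\bar U-\delta t-R^{-3}|x|^2$ attains its maximum over $[0,TR^2]\times\mathbb R^d$ at a point $z$ with $|x|\le CR^3$. There $\mathcal X(z)\le r$.

Suppose $t\ge r^2$. Let $P$ be $P_z$ plus the tangent at $x$ of $R^{-3}|\cdot|^2$, and let $w=U-\hat P$. On $Q_r(z)$,
$$w(z')\le w(z)-\delta(t-t')+Cr^2R^{-\alpha/2}.$$
But $w(z)=\mathbf E_zw(Z_\zeta)$ for some diffusion, with $\zeta$ the exit time from $Q_r(z)$. By Lemma 2.1(i), this is impossible for large $C_1$. Hence $t<r^2$, and (3.5) bounds the maximum by $CR$. This proves the upper bound. The lower bound is proved in the same way.

(ii) For $r\ge\sqrt t$, use (3.5). Otherwise put $r_*=\sqrt t\wedge R^{1-\alpha/8}$. By (3.5) or by (i), $|U-P_z|\le C_2r_*^{2-\beta}$ on $Q_{r_*}(z)$.

Apply Lemma 3.2 successively at the scales $r'=\theta^jr_*\ge r$, with $\delta=C_2(r')^{-\beta}$. This is allowed if $r_1$ is large. The changes in the Hessian form a geometric series with sum at most $Cr^{-\beta}$. So the last polynomial can be replaced by $P_z+\pi$ at a cost $Cr^{2-\beta}$. ∎

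## 4. Differentiability of the effective operator

**Lemma 4.1.** *Let $z$ and $r$ be as in Proposition 3.3(ii), let $|N|\le1$, and let $\zeta$ be a stopping time not exceeding the exit time from $Q_r(z)\cap\{t'>0\}$. On $\Omega_R$, the optimal diffusion satisfies*
$$\mathbf E_z\int_0^\zeta a(Z_s):N\,ds\le\big[\bar F(M(z)+N)-\bar F(M(z))\big]\,\mathbf E_z\zeta+Cr^{2-\beta}.$$

*Proof.* Let
$$q(z')=\tfrac12(x'-x)\cdot N(x'-x)+(t'-t)\big[\bar F(M(z)+N)-\bar F(M(z))\big],$$
and let $P=P_z+\pi+q\in\mathcal P$. By (2.3), $w=\hat P-U$ satisfies $w(z)\ge\mathbf E_zw(Z_\zeta)$. Since $|w-q|\le Cr^{2-\beta}$, we get $\mathbf E_zq(Z_\zeta)\le Cr^{2-\beta}$. Itô's formula turns this into the claim. ∎

**Proposition 4.2.** *$\bar F$ is of class $C^1$.*

*Proof.* Fix $M$ and $N$ with $|N|=1$. Let $\kappa_-\le\kappa_+$ be the one-sided derivatives of $y\mapsto\bar F(M+yN)$ at $0$. By convexity it suffices to show that $\kappa_-=\kappa_+$. Take $T=2$ and $U=\frac12x\cdot Mx+V_0^M$. Given a small $\delta>0$, we choose $r$ large, then $y>0$ small, then $R$ large.

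*Step 1: perturbations of the noise that measure diffusivity.* For $t\ge r^2$ define
$$k_z(z')=\tfrac{c_r}2\,1_{\{r^2/2\le t-t'\le r^2-1\}}\,1_{\{|x'-x|\le r^2\}}\,(x'-x)\cdot N(x'-x).$$
Convolving with $\rho$ smooths the time cutoff into a function $\chi(t-t')\ge0$ and adds lower-order terms. We choose $c_r\asymp r^{-4}$ so that $\int s\chi(s)ds=1$. The terms linear in $x'-x$ have mean zero along any diffusion. So Itô's formula and Lemma 2.1(i) give, for every $b$-diffusion,
$$\mathbf E_z\int_0^{r^2}\rho*k_z(Z_s)\,ds=\mathbf E_z\int_0^{r^2}W(s)\,b(Z_s):N\,ds+O(r^{-2}),\tag{4.1}$$
where $W(s)=\int_s^{r^2}\chi\ge0$ and $\int W=1$.

Set
$$\Gamma_\pm(z)=\pm\,y^{-1}\big(U^{\pm yk_z}(z)-U(z)\big).$$
By (4.1), $|\Gamma_\pm|\le C$. By (2.3), the quantity (4.1) for the optimal diffusion lies between $\Gamma_-$ and $\Gamma_+$. By Lemma 2.2(ii), $\mathbb E(\Gamma_+-\Gamma_-)\le C_ry$.

Call $z\in\mathcal D_R$ *regular* if $t\ge r^2$, $\mathcal X(z)\le r$ and $\Gamma_+(z)-\Gamma_-(z)\le\delta$. The last two conditions fail with probability at most $\delta^{d+1}$.

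At a regular point, apply Lemma 4.1 in $Q_{\lambda r}(z)$ to $\pm y_0N$, where $\lambda$ is large and $y_0$ is small, both depending only on $\delta$. With Lemma 2.1(i), this gives on $\Omega_R$
$$\kappa_-s-\delta r^2\le\mathbf E_z\int_0^sa(Z_{s'}):N\,ds'\le\kappa_+s+\delta r^2,\qquad s\le r^2 .$$
Integrating against $\chi$, we find
$$\kappa_--C\delta\le\Gamma_-\le\Gamma_+\le\kappa_++C\delta\quad\text{at regular points.}\tag{4.2}$$

*Step 2: two nearly optimal diffusions.* Let $e=y/r^2$ and $U_e=\frac12x\cdot(M+eN)x+V_0^{M+eN}$. Let $b\in\partial F(\nabla^2U_e)$ be the optimal coefficient of $U_e$. Its regret relative to $U$ is
$$\mathfrak r=F(\nabla^2U)-F(\nabla^2U_e)-b:(\nabla^2U-\nabla^2U_e)\ge0 .$$
A direct computation and convexity give
$$(\partial_t-b:\nabla^2)(V_0^{M+eN}-V_0^M)=e\,b:N-\mathfrak r,$$
$$(\partial_t-b:\nabla^2)(U^{yk_z}-U)\ge y\,\rho*k_z-\mathfrak r .$$

Start the $b$-diffusion at $z_0=(2R^2,0)$. The first identity, (3.1) and the inequality $\bar F(M+eN)-\bar F(M)\ge e\kappa_+$ give
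$$\mathbf E_{z_0}\int_0^{2R^2}(b:N-\mathfrak r/e)(Z_s)\,ds\ge2R^2\kappa_+-CR/e\quad\text{on }\Omega_R.$$
The second relation and (4.1) give
$$\Gamma_+(z)\ge\mathbf E_z\int_0^{r^2}\big(W(s)\,b(Z_s):N-\mathfrak r(Z_s)/y\big)\,ds-Cr^{-2}.$$
Integrate the last inequality along the path and use the Markov property. The regret then appears with coefficient at most $r^2/y=1/e$, so the two inequalities combine to
$$\mathbf E_{z_0}\int_0^{2R^2-r^2}\Gamma_+(Z_s)\,ds\ge2R^2(\kappa_+-\delta).\tag{4.3}$$
In the same way, the optimal diffusion of $U_{-e}$ satisfies
$$\mathbf E_{z_0}\int_0^{2R^2-r^2}\Gamma_-(Z_s)\,ds\le2R^2(\kappa_-+\delta).\tag{4.4}$$

*Step 3: conclusion.* By (2.2) and Markov's inequality, there is a realisation in $\Omega_R$ with two properties:

- every diffusion from $z_0$ spends expected time at most $C\delta R^2$ at non-regular points with $t\ge0$;
- regular points fill at least two thirds of $Q_R(R^2,0)$.

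Let $\bar\kappa=(\kappa_++\kappa_-)/2$. One of the sets $\{\text{regular},\ \Gamma_-\le\bar\kappa\}$ and $\{\text{regular},\ \Gamma_->\bar\kappa\}$ fills a third of this cylinder.

In the first case, Lemma 2.1(iii) shows that the diffusion in (4.3) spends time at least $cR^2$ where $\Gamma_+\le\bar\kappa+\delta$. By (4.2), the left side of (4.3) is then at most
$$2R^2(\kappa_++C\delta)-cR^2(\kappa_+-\kappa_-)/2 .$$
So $\kappa_+-\kappa_-\le C\delta$. In the second case, (4.4) gives the same bound. Since $\delta$ is arbitrary, $\kappa_+=\kappa_-$. ∎

Propositions 3.3(i) and 4.2 prove Theorem 1.2(i).

The matrix $A=D\bar F(\nabla^2\bar u)$ is uniformly continuous on $[0,T]\times\mathbb R^d$. Extend it constantly in time for $t\ge T$, by the identity for $t\le-1/4$, and by linear interpolation on $[-1/4,0]$. Put $A_R=A(\cdot/R)$. Extend the optimal coefficient by $a=A_R$ for $t\le0$.

**Corollary 4.3.** *For every $\delta>0$ there is $r_\delta\ge1$ such that the following holds on $\Omega_R$ for large $R$. If $z\in\mathcal D_R$, $r_\delta\vee\mathcal X(z)\le r\le R^{1/2}$, and $\zeta$ is the exit time from $Q_r(z)$, then*
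$$\Big|\mathbf E_z\int_0^\zeta(a-A_R)(Z_s)\,ds\Big|\le\delta r^2 .$$

*Proof.* Apply Lemma 4.1 with the stopping time $\zeta\wedge t$ and the matrices $\pm yN$, where $N$ runs through an orthonormal basis. Divide by $y$, and take $y$ small and then $r_\delta$ large. The oscillation of $A_R$ on $Q_r(z)$ tends to zero as $R\to\infty$. ∎

## 5. Higher integrability of the optimal density

Fix $t_1\in(0,T)$ and $0\le\phi\in C_c(\mathbb R^d)$. Start the optimal diffusion at time $R^2t_1$ with density $\phi(\cdot/R)$, and let $p$ be its occupation density, negative times included. Let $\bar p=\bar\phi(\cdot/R)$ be the corresponding density for the $A_R$-diffusion.

We use the $L^q$ theory for uniformly continuous coefficients [Kry08]. If $\partial_t\varphi=A:\nabla^2\varphi+f$ on a bounded time interval with zero initial datum, then
$$\sup_t\|\varphi(t)\|_{L^q}+\|\nabla^2\varphi\|_{L^q}\le C\|f\|_{L^q},\qquad1<q<\infty.\tag{5.1}$$
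The constant depends on $A$ only through $\Lambda$ and its modulus of continuity. By duality, $\bar\phi\in L^8([-1,T]\times\mathbb R^d)$.

For small $\delta>0$, define the scale
$$\ell(z)=R^{1/4}\wedge\sup_{z'}\big\{\delta^{-1}r_\delta\mathcal X(z')-|z-z'|/100\big\}.$$
It is $\frac1{100}$-Lipschitz, it is at least $2$, and its moments are bounded uniformly in $z$ and $R$. On $\Omega_R$, for large $R$, Corollary 4.3 applies at every $z\in\mathcal D_R$ with $r=\delta\ell(z)$.

Take $0\le\chi_0\in C_c^\infty(\mathcal B_1)$ equal to $1$ on $\mathcal B_{1/2}$, and set
$$Sf(z)=\mathsf c(z)\int\ell(z')^{-d-2}\chi_0\Big(\frac{z-z'}{\ell(z')}\Big)f(z')\,dz',$$
where $\mathsf c(z)\asymp1$ is chosen so that $S1=1$. The operator $S$ and its adjoint $S^*$ are bounded on every $L^q$. The function $Sf$ is smooth, and its derivatives on the scale $\ell(z)$ are bounded by the average of $|f|$ over $\mathcal B_{2\ell(z)}(z)$.

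Write $\mathcal E=[-R^2/2,TR^2]\times\mathbb R^d$ and $\|f\|_q^q=R^{-d-2}\int_{\mathcal E}|f|^q$.

**Proposition 5.1.** *There is $C$ such that, for all small $\delta$ and all $R\ge R(\delta)$, on $\Omega_R$,*
$$\|S^*p\|_8\le C,\qquad\|S^*(p-\bar p)\|_8\le C\delta .$$

*Proof.* Let $A^\delta$ be a mollification of $A$ with $|A^\delta-A|\le\delta$ and $A^\delta=A$ for $t\le-1/3$. Let $f$ be bounded, with compact support in $\mathcal E$, and $\|f\|_{8/7}\le1$. Solve
$$\partial_t\varphi=A_R^\delta:\nabla^2\varphi+Sf,\qquad\varphi=0\ \text{ for }t\le-R^2 .$$
Itô's formula for the two diffusions gives
$$\int f\,S^*(p-\bar p)=\int p\,(a-A_R):\nabla^2\varphi+\int(p-\bar p)\,(A_R-A_R^\delta):\nabla^2\varphi .\tag{5.2}$$

Let $\Theta(z)$ be the supremum of $|\nabla^2\varphi|$ on $\mathcal B_{3\ell(z)}(z)$ plus $\ell(z)$ times its parabolic Lipschitz constant there. For large $R$, the coefficient $A_R^\delta$ is nearly constant on scales below $10R^{1/4}$. Interior Schauder estimates and the parabolic Poincaré inequality therefore bound $\Theta(z)$ by $C$ times the average of $|\nabla^2\varphi|+|f|$ over $\mathcal B_{10\ell(z)}(z)$. This averaging is bounded on $L^{8/7}$, because $10\ell$ is $\frac1{10}$-Lipschitz. By (5.1),
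$$\|\Theta\|_{8/7}\le C,\qquad\sup_{\mathcal E}\Theta\le CR^{d+2},$$
with $C$ independent of $\delta$.

Cut the optimal path into steps. A step that starts at $z$ ends at the exit time $\zeta$ from $Q_r(z)$, where $r=\delta\ell(z)$. For $z'\in Q_r(z)$, both the size of $\nabla^2\varphi$ on $\mathcal B_{\ell(z)}(z)$ and $\ell(z)$ times its Lipschitz constant there are at most $CS\Theta(z')$. If $z\in\mathcal D_R$, freeze $\nabla^2\varphi$ at $z$ and use Corollary 4.3 and $\mathbf E_z\zeta\ge cr^2$. This gives
$$\Big|\mathbf E_z\int_0^\zeta\big((a-A_R):\nabla^2\varphi\big)(Z_s)\,ds\Big|\le C\delta\,\mathbf E_z\int_0^\zeta S\Theta(Z_s)\,ds .$$
Steps that start at negative times contribute nothing. The path leaves $B_{R^2}$ with probability at most $Ce^{-cR^2}$. Summing over the steps, the first term on the right of (5.2) is at most
$$C\delta\int_{\mathcal E}\Theta\,S^*p+e^{-R}R^{d+2}$$
in absolute value. The second term is at most $C\delta\int_{\mathcal E}\Theta\,S^*(p+\bar p)$, because $|\nabla^2\varphi|\le CS\Theta$.

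By duality,
$$\|S^*(p-\bar p)\|_8\le C\delta\,(\|S^*p\|_8+1).$$
The norm $\|S^*p\|_8$ is finite, and $\|S^*\bar p\|_8\le C$. For small $\delta$ it can therefore be absorbed. ∎

Define the fluctuation
$$X_R=\varepsilon^{-1-d/2}\big\langle(u_\varepsilon-\mathbb Eu_\varepsilon)(t_1),\phi\big\rangle .$$
By Lemma 2.2,
$$D_zX_R=R^{-1-d/2}\,\Phi_R(z/R),\qquad\Phi_R(z)=\big(\check\rho*(p1_{t>0})\big)(Rz).$$

**Corollary 5.2.** *For large $R$ and all $\lambda\ge1$,*
$$\mathbb E\int_{|x|\le\lambda}\Phi_R^4\le C\lambda^d,\qquad\mathbb E\int_{|x|\ge\lambda}\Phi_R^2\le Ce^{-c\lambda^2}.$$

*Proof.* Fix a small $\delta$. Pointwise, $\check\rho*p\le C\ell^{d+2}S^*p$. On $\Omega_R$, use Proposition 5.1, the Cauchy–Schwarz inequality and the moments of $\ell$. Off $\Omega_R$, use $\Phi_R\le CR^d$. This proves the first bound. By Lemma 2.1(i), $\int_{|x|\ge\lambda}\Phi_R\le Ce^{-c\lambda^2}$. Interpolating between $L^1$ and $L^4$ on dyadic shells gives the second. ∎

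## 6. Gaussian fluctuations

From now on we set $\bar\phi=0$ for $t<0$.

### 6.1. Two-scale expansion of the Malliavin derivative

Fix a smooth probability density $\chi_1$ on $[1,2]$. For $L\ge10$, and for $z$ at least one time unit after the initial time of a solution $U$, put
$$w_z(z')=D_zU(z')=\mathbf E_{z'}\int_0^\infty\rho(Z_s-z)\,ds,$$
$$H_z(z')=L^{-2}\chi_1\Big(\frac{t'-t}{L^2}\Big)w_z(z'),\qquad\mathfrak n_L[U](z)=\int H_z(z')\,dz' .$$
Thus $\mathfrak n_L[U](z)$ is the total response, after a time of order $L^2$, to an impulse at $z$. For $t+1<t'\le t+2L^2$, we have
$$\int w_{(t,x)}(z')\,dx=1,\qquad|\nabla_{t,x}w_z(z')|\le C,\qquad w_z(z')\le Ce^{-c|x'-x|^2/L^2}.\tag{6.1}$$
The first identity holds for all $t'>t+1$. In particular $\mathfrak n_L\le C_L$.

**Lemma 6.1.** *We have*
$$\lim_{L\to\infty}\limsup_{R\to\infty}\ \mathbb E\int_{t\ge R^{-2}}\big|\Phi_R(z)-\bar\phi(z)\,\mathfrak n_L[U](Rz)\big|\,dz=0 .$$

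*Proof.* For $1\le t\le R^2t_1-2L^2$, the Markov property gives $\check\rho*p(z)=\int H_z\,p$. The remaining time layers are negligible as $R\to\infty$, and so is the event $\Omega_R^c$. Below, $dz$-integrals are over this range of times.

By (6.1), $\int H_z(z')\,dz\le1$. Let $|z'-z''|\le L/8$. The Hölder and Harnack estimates of Lemma 2.1(iv) give
$$|H_z(z')-H_z(z'')|\le C\big(|z'-z''|/L\big)^\alpha L^{-2}\,1_{\{L^2/2\le t'-t\le3L^2\}}\,w_z(t'+L^2,x').$$
Integrating in $z$ and using (6.1), we obtain
$$\int|H_z(z')-SH_z(z')|\,dz\le C\big(1\wedge\ell(z')/L\big)^\alpha .$$
With $\nu=p-\bar p$, it follows that
$$\int\Big|\int H_z\,\nu\Big|\,dz\le\int_{\mathcal E}|S^*\nu|+C\int_{\mathcal E}(1\wedge\ell/L)^\alpha\,(p+\bar p).$$

Divide by $R^{d+2}$. By Proposition 5.1 and Lemma 2.1(i), the first term is at most $C(\delta\lambda^d+e^{-c\lambda^2})$ for any $\lambda\ge1$. By (2.2), the expectation of the second term tends to zero as $L\to\infty$ with $\delta$ fixed, uniformly in $R$.

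Finally, the Gaussian bound in (6.1) and the continuity of translations in $L^1$ give, for fixed $L$,
$$R^{-d-2}\int\Big|\int H_z\,\bar p-\bar p(z)\,\mathfrak n_L[U](z)\Big|\,dz\to0 .$$
Let $R\to\infty$, $L\to\infty$, $\delta\to0$ and $\lambda\to\infty$, in this order. ∎

Next we show that $\mathfrak n_L[U]$ depends on the past only through the local curvature. Define
$$\mathfrak n_{L,r}^M=r^{-2}\int_{r^2}^{2r^2}\mathfrak n_L\big[\tfrac12x\cdot Mx+V^M_{-s}\big](0)\,ds .$$
This is jointly measurable in $M$ and the noise, being built from limits of difference quotients. By (6.1) and spatial stationarity, $\mathbb E\,\mathfrak n^M_{L,r}=1$.

**Lemma 6.2.** *For every $L$ and every compact $E\subset(0,T)\times\mathbb R^d$,*
$$\lim_{r\to\infty}\limsup_{R\to\infty}\ \mathbb E\int_E\big|\mathfrak n_L[U](Rz)-\mathfrak n_{L,r}^{\nabla^2\bar u(z)}\circ\tau_{Rz}\big|\,dz=0 .$$

*Proof.* Fix $(s_0,x_0)$ within distance $2r$ of the dilated set $RE$. Put
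$$z_0=(s_0+9r^2,x_0),\qquad\mathcal Q=[s_0+r^2,s_0+2r^2]\times B_r(x_0),\qquad U'=\tfrac12x\cdot M(z_0)x+V_{s_0}^{M(z_0)}.$$
The event $\Omega_R\cap\{\mathcal X(z_0)\le r\}$ has probability tending to one. On it, Proposition 3.3(ii) and (3.1) give $|U-U'-\pi|\le Cr^{2-\beta}$ on $Q_{3r}(z_0)$.

Apply Lemma 2.1(v) with $\lambda=r^{\beta/2}$. For all $z\in\mathcal Q$ outside a fraction $Cr^{-\gamma\beta/2}$, there is another affine function $\pi$ such that, with $z_1=(t+2L^2,x)$,
$$|U-U'-\pi|\le Cr^{-\beta/2}\big(1+|\cdot-z_1|^2\big)\quad\text{on }Q_{r/2}(z_1).\tag{6.2}$$
For large $R$, this remains true if $M(z_0)$ is replaced by $M(z)$ in the definition of $U'$, because $|M(z)-M(z_0)|\le C(r/R)^\alpha$. We make this replacement.

Let $k$ be a bounded probability density supported in $\mathcal B_1$, translated to $z$, and let $|y|\le1$. The function $U^{yk}-U'^{\,yk}-\pi$ solves a homogeneous linear equation in $[t-3,t+2L^2]\times B_{r/2}(x)$. It equals $U-U'-\pi$ on the bottom of this cylinder, and differs from it by at most $C_k$ on the side. By (6.2) and Itô's formula, throughout the cylinder
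$$|U^{yk}-U'^{\,yk}-\pi|(z')\le\mathfrak e:=C_{k,L}\,r^{-\beta/2}\big(1+|x'-x|^2\big).$$

Consider the convex functions $f(y)=U^{yk}(z')$ and $\tilde f(y)=U'^{\,yk}(z')$. They agree up to a constant and an error $\mathfrak e$. Comparing derivatives with difference quotients gives, for $0<y\le1$,
$$|f'(0)-\tilde f'(0)|\le y^{-1}\big[f(y)+f(-y)-2f(0)+2\mathfrak e\big].$$
By Lemma 2.2(ii), the mean of the right side is at most $C_ky+2\mathfrak e/y$. The derivatives $f'(0)$ and $\tilde f'(0)$ are the $k$-averages of $D_\cdot U(z')$ and $D_\cdot U'(z')$.

Let $R\to\infty$, then $r\to\infty$, then $y\to0$, and then shrink $k$ to a point mass. The last step is justified by the gradient bound in (6.1). The Gaussian bound in (6.1) controls large $|x'-x|$ and the exceptional set. We conclude that
$$|\mathcal Q|^{-1}\,\mathbb E\int_{\mathcal Q}\big|\mathfrak n_L[U](z)-\mathfrak n_L[U'](z)\big|\,dz\to0,$$
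uniformly in $(s_0,x_0)$. Averaging over $(s_0,x_0)$ proves the lemma. ∎

**Proposition 6.3.** *There is a measurable family of random variables $\mathfrak m^M\ge0$, depending only on $F$ and $\rho$, with $\mathbb E\,\mathfrak m^M=1$ and $\mathbb E(\mathfrak m^M)^2$ locally bounded in $M$, such that*
$$\Phi_R(z)-\bar\phi(z)\,\mathfrak m^{\nabla^2\bar u(z)}\circ\tau_{Rz}\longrightarrow0\quad\text{in }L^2(\Omega\times\mathbb R^{1+d}).$$

*Proof.* First take $g=\frac12x\cdot Mx$, so that $\nabla^2\bar u\equiv M$. Shifts preserve $\mathbb P$, so Lemma 6.2 shows that $\mathfrak n^M_{L,r}$ is Cauchy in $L^1(\Omega)$ as $r\to\infty$. Call the limit $\mathfrak n_L^M$.

For general $g$, Lemmas 6.1 and 6.2 and dominated convergence now give
$$\lim_{L\to\infty}\limsup_{R\to\infty}\ \mathbb E\int\big|\Phi_R(z)\circ\tau_{-Rz}-\bar\phi(z)\,\mathfrak n_L^{\nabla^2\bar u(z)}\big|\,dz=0.$$
Hence $\bar\phi\,\mathfrak n_L^{\nabla^2\bar u}$ is Cauchy in $L^1$ as $L\to\infty$. For quadratic $g$, this defines $\mathfrak m^M=\lim_L\mathfrak n_L^M$ in $L^1(\Omega)$. For general $g$, it shows that
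$$\Phi_R(z)\circ\tau_{-Rz}\to\bar\phi(z)\,\mathfrak m^{\nabla^2\bar u(z)}\quad\text{in }L^1 .$$
Corollary 5.2 upgrades this to $L^2$. For quadratic $g$, the constants in that corollary depend only on a bound for $|M|$, which gives the local boundedness. ∎

### 6.2. Proof of Theorem 1.2(ii)

Put
$$\mu^M=\mathbb E[\mathfrak m^M\,|\,\mathcal F_0],\qquad\sigma^2(M)=\mathbb E(\mu^M)^2 .$$
Since $\mathbb E\mu^M=1$, we have $\sigma\ge1$. By the Clark–Ocone formula [Nua06] and Proposition 6.3,
$$X_R=R^{-1-d/2}\int\bar\phi(z/R)\,\big(\mu^{M(z)}\circ\tau_z\big)\,\xi(dz)+o_{L^2}(1).\tag{6.3}$$
By linearity, this holds for test functions of either sign.

For any $\Psi\in L^1(\mathbb R^{1+d}\times\Omega)$,
$$\int\Psi(z,\cdot)\circ\tau_{Rz}\,dz\to\int\mathbb E\Psi(z,\cdot)\,dz\quad\text{in }L^1(\Omega).\tag{6.4}$$
Indeed, by density it suffices to consider the product of a test function and a bounded local random variable. For such a product, (6.4) follows from finite range of dependence.

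Now take a linear combination of finitely many variables (6.3), with total weight $\bar\phi$, and of the original noise tested against $\psi$. Up to $o_{L^2}(1)$, it is the terminal value of a continuous martingale. By (6.4), its quadratic variation converges in $L^1(\Omega)$ to the constant
$$\int\big(\sigma^2(\nabla^2\bar u)\,\bar\phi^2+2\bar\phi\psi+\psi^2\big)\,dz.$$
So it converges in law to a centred Gaussian with this variance, and its variance converges as well. This is the law of the same linear combination for (1.3). ∎

## 7. Application to singular HJB equations

We prove Theorem 1.1. Now $F$ is positively homogeneous, so $\varepsilon^{1+d/2}h_\varepsilon$ solves (1.2) with $g=\varepsilon^{1+d/2}h_0$. Let $h_\varepsilon^0$ be the solution with $h_0=0$, and set
$$\bar A=D\bar F(0),\qquad\sigma=\sigma(0),\qquad\bar c=\bar F(0),\qquad c_\varepsilon(t)=\mathbb Eh^0_\varepsilon(t,0).$$
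Theorem 1.2 with $g=0$ gives the convergence for $h_0=0$. The asymptotics of $c_\varepsilon$ follow from (3.3).

*General initial data.* The solution map is a contraction in the supremum norm, so we may assume $h_0\in C_b^\infty$. By (2.3), $(h_\varepsilon-h_\varepsilon^0)(t,x)$ lies between the values of
$$\mathbf E_{Rz}\,h_0(X_{R^2t}/R)$$
for the optimal diffusions of the two solutions. Corollary 4.3 is uniform in $g$, so it applies to both. In both cases $A\to\bar A$ uniformly on $[0,T]\times\mathbb R^d$.

Let $\psi(t)=e^{t\bar A:\nabla^2}h_0$. By Itô's formula, each of the two values differs from $\psi(z)$ by
$$R^{-2}\,\mathbf E_{Rz}\int_0^{R^2t}(a-\bar A)(Z_s):\nabla^2\psi(Z_s/R)\,ds .$$
Cut the path at exit times from cylinders of radius $R^{1/2}$. Corollary 4.3 shows that this quantity tends to zero on $\Omega_R$, locally uniformly in $z$. Hence $h_\varepsilon-h^0_\varepsilon\to\psi$ in probability, and the convergence in Theorem 1.1 follows.

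Assume from now on that $\mathcal A$ contains two matrices $a_1\ne a_2$. Write $V=V_0^0$ and $m(t)=\mathbb EV(t,0)$.

*Positivity of $\bar c$.* Put $a_0=(a_1+a_2)/2$, $b=(a_1-a_2)/2$ and
$$G=F(\nabla^2V)-a_0:\nabla^2V\ \ge\ |b:\nabla^2V| .$$
Since $(\partial_t-a_0:\nabla^2)V=\eta+G$, in the sense of distributions
$$b:\nabla^2\eta=(\partial_t-a_0:\nabla^2)(b:\nabla^2V)-b:\nabla^2G .$$
Take test functions $\psi\ne0$ and $\psi_1\ge0$, with $\psi_1=1$ on the support of $\psi$. Let $\psi^s,\psi_1^s$ be their translates by a large time $s$. Then
$$\mathbb E\Big|\int\psi^s\,b:\nabla^2\eta\Big|\le C\,\mathbb E\int\psi_1^s\,G=-C\int\partial_t\psi_1^s\;m .$$
The left side is a positive constant, because the Fourier transforms of $\psi$ and $\rho$ vanish only on null sets. By (3.3), the average of the right side over $s$ tends to $C\bar c\int\psi_1$. Hence $\bar c>0$.

*Creation of noise.* Take $g=0$ and $0\le\phi\ne0$. By homogeneity, $F(\nabla^2V)=a:\nabla^2V$ for the optimal coefficient, so $V(z)=\int\eta\,p_z$. Therefore
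$$R^{-d-2}\,\mathbb E\int_{t>0}\eta\,p\to\bar c\,t_1\int\phi>0 .$$
Let $\vartheta$ be a smooth mollifier. If it is narrow enough, (2.2) shows that replacing $\eta$ by $\vartheta*\eta$ changes the left side by less than half of this limit. After this replacement, the left side equals
$$\mathbb E\int\Phi_R(z)\,(\vartheta*\xi)(Rz)\,dz .$$
Proposition 6.3 and Corollary 5.2 then give
$$\mathbb E\big[\mathfrak m^0\,(\vartheta*\xi)(0)\big]>0.$$

Choose $0\le\psi\in C_c$ with $\int\psi\bar\phi>0$. Let $Y_R$ be the double Wiener integral of $R^{-1-d/2}\psi(z/R)\vartheta(z-z')$. Then $\mathbb EY_R^2\le C$. By Gaussian integration by parts and Proposition 6.3,
$$\mathbb E[X_RY_R]=\mathbb E\int\Phi_R(z)\,\psi(z)\,(\vartheta*\xi)(Rz)\,dz\ \longrightarrow\ \mathbb E\big[\mathfrak m^0\,(\vartheta*\xi)(0)\big]\int\psi\bar\phi>0 .$$
So the component of $X_R$ in the second Wiener chaos stays bounded away from zero. Its component in the first chaos has squared norm $\int(\mathbb E\Phi_R)^2\to\int\bar\phi^2$. Its total variance tends to $\sigma^2\int\bar\phi^2$. Hence $\sigma>1$. ∎
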